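\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\IP}{\mathbb P}
\newcommand{\IK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Fn}{Fn}

\title{Lines on non-ruled surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number of lines on an irreducible, non-ruled projective surface \(X\) of degree \(d\), with arbitrary singularities and in arbitrary characteristic \(p\). We prove that either \(X\) is projectively equivalent to a Fermat surface of degree \(p^e+1\), or \(X\) contains \(O(d^3)\) lines. We deduce that \(n\) lines in \(\IP^3\) over any field, with at most \(B\) of them on a plane or quadric, meet in \(O(n^{5/3}+Bn)\) points. Explicit examples show that the exponents \(3\) and \(5/3\) are optimal in every positive characteristic.
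\end{abstract}

\maketitle

\section{Introduction}

We call an irreducible projective surface \(X\) \emph{non-ruled} if it contains only finitely many lines, and we write \(|{\Fn X}|\) for their number. The ground field \(\IK\) is algebraically closed of characteristic \(p\geq 0\). A surface is \emph{Hermitian} if it is projectively equivalent to
\[
x_0^{q+1}+x_1^{q+1}+x_2^{q+1}+x_3^{q+1}=0
\]
for some power \(q>1\) of \(p\). A Hermitian surface of degree \(d\) contains \(d^2(d^2-3d+3)\) lines. The purpose of this paper is to determine how fast the number of lines can grow on all other surfaces.

\subsection{Background}

In characteristic \(0\), the flecnodal divisor of Salmon and Clebsch gives \(|{\Fn X}|\leq d(11d-24)\). Its behavior in positive characteristic was studied by Voloch \cite{Vo}, and the bound survives when \(p>d\) (see also \cite{Ko}). For smooth surfaces it was improved by Segre \cite{Se} and by Bauer and Rams \cite{BR}.

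In small characteristic the flecnodal equation may vanish identically, and precise results have mostly concerned quartics. For \(p=3\), Rams and Sch\"utt \cite{RS} and Degtyarev \cite{De} showed that the Hermitian quartic, with its \(112\) lines, is the only optimal smooth quartic. Veniani \cite{Ve} allowed rational double points and found a wide gap: every other such quartic contains at most \(67\) lines.

In arbitrary degree, Koll\'ar \cite{Ko} proved that \(|{\Fn X}|\leq d^4\). Page, Ryan and Smith \cite{PRS} proved that a smooth surface contains at most \(d^2(d^2-3d+3)\) lines, and that for \(d>3\) only Hermitian surfaces attain this number. They also raised the question of what can happen between quadratic and quartic growth.

The same difficulty appears in incidence geometry. Guth and Katz \cite{GK2} showed that \(n\) lines in real \(3\)-space, with \(O(\sqrt n)\) of them on any plane or quadric, meet in \(O(n^{3/2})\) points. Koll\'ar \cite{Ko} extended this to characteristic \(p>\sqrt n\). Both proofs use the flecnodal divisor. With the bound \(d^4\) in its place, the method gives the exponent \(7/4\).

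\subsection{Principal results}

Our main theorem shows that in large degree the gap below the Hermitian surface amounts to a full factor of \(d\), whatever the singularities are.

\begin{theorem}[see \S\ref{sub:main}]\label{thm:main}
There is an absolute constant \(C\) with the following property. If a non-ruled surface \(X\subset\IP^N\) of degree \(d\) is not Hermitian, then \(|{\Fn X}|\leq Cd^3\).
\end{theorem}

For every \(p>0\) and every \(d\geq p+2\), Example~\ref{ex:cubic} provides such a surface with at least \((d-1)^3/p^2\) lines. Thus, in a fixed positive characteristic, Theorem~\ref{thm:main} gives the correct order of magnitude in all large degrees.

The proof also keeps track of the characteristic. Let \(q_*\) be the largest power \(p^e\leq 20d\), with \(e\geq0\), and put \(q_*=1\) if \(p=0\).

\begin{addendum}[see \S\ref{sub:main}]\label{add:main}
Under the hypotheses of Theorem~\ref{thm:main}, one has \(|{\Fn X}|\leq C'q_*d^2\) for an absolute constant \(C'\).
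\end{addendum}

As an application, we find the form that the theorem of Guth and Katz takes over an arbitrary field.

\begin{theorem}[see \S\ref{sub:inc}]\label{thm:inc}
There is an absolute constant \(C''\) with the following property. Consider \(n\) lines in \(\IP^3\), at most \(B\) of which lie on any plane or quadric. Then at most \(C''(n^{5/3}+Bn)\) points lie on two or more of the lines.
\end{theorem}

By Example~\ref{ex:inc}, the exponent \(5/3\) cannot be lowered in any positive characteristic, even when \(B=O(n^{1/3})\).

We do not determine the best constants, so our results do not improve the known bounds for quartics. We also do not know whether Addendum~\ref{add:main} is sharp when \(1\ll q_*\ll d\).

\subsection{Contents of the paper}

We look for two coprime equations satisfied by the slopes of the lines, and we estimate the degree of their resultant. This is set up in Section~\ref{sec:prel}.

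Section~\ref{sec:core} contains the main argument. The difficult surfaces are those whose second fundamental form vanishes identically, called \emph{flexy} in \cite{EH}. The Gauss map of such a surface is the \(q\)-th power of a map \(g\). We show that, if there are many lines, then \(g\) is linear with coefficients that are \(Q\)-th powers, for larger and larger powers \(Q\) of \(p\). Once \(Q>2d\), B\'ezout's theorem forces the surface to be Hermitian.

The principal results are proved in Section~\ref{sec:proofs}, and the examples are given in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prel}

In this section and the next, \(X\subset\IP^3\) is a non-ruled surface of degree \(d\geq3\) with function field \(K\). All implied constants are absolute. A property holds for \emph{almost all} lines of \(X\) if it fails for \(O(q_*d^2)\) of them, and \(X\) has \emph{few lines} if \(|{\Fn X}|=O(q_*d^2)\).

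\subsection{Taylor expansions}

We choose general affine coordinates \(u,v,z\). The equation \(f\) of \(X\) is then monic of degree \(d\) in \(z\), and the polar surface defined by \(f_z\) contains no component of the curve of \(X\) at infinity. Every line \(\ell\subset X\) is parametrized by \(u\), and its \emph{slope} is the constant \(c_\ell=dv/du\). We use the column vectors
\[
x=(1,u,v)^T,\qquad \hat x=(1,u,v,z)^T.
\]

Since \(K/\IK(u,v)\) is separable, there is a unique \(\IK\)-homomorphism \(\tau\colon K\to K[[s,t]]\) with \(\tau\varphi(0,0)=\varphi\), \(\tau u=u+s\) and \(\tau v=v+t\). The coefficients of \(\tau\varphi\) are the Hasse derivatives of \(\varphi\). The map \(\tau\) is \emph{iterative}: applying it to the coefficients of \(\tau\varphi(s',t')\) gives \(\tau\varphi(s+s',t+t')\). We define polynomials \(D_i\varphi\in K[w]\) of degree at most \(i\) by
\[
\tau\varphi(T,wT)=\sum_{i\geq0}D_i\varphi(w)\,T^i .
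\]

Let \(p>0\) and let \(Q\) be a power of \(p\). We write \(K^{[Q]}\) for the subfield of \(Q\)-th powers, and \(m^{[Q]}\) for the entrywise \(Q\)-th power of a matrix \(m\). We need two standard facts.
\begin{itemize}
\item[(F1)] One has \(\varphi\in K^{[p]}\) if and only if \(\varphi_u=\varphi_v=0\). Hence, if \(\tau\varphi\equiv\varphi\) modulo \((s,t)^n\), then \(\varphi\in K^{[Q]}\) for the least power \(Q\geq n\).
\item[(F2)] The monomials \(u^iv^j\) with \(0\leq i,j<Q\) are linearly independent over \(K^{[Q]}\). Hence a ternary form over \(K^{[Q]}\) of degree less than \(Q\) that vanishes at \(x\) is zero.
\end{itemize}

\subsection{Heights}

Divisors are taken on the normalization of \(X\), and their degrees are measured by the pullback of \(\cO(1)\). The \emph{height} \(h\) of a finite family of elements of \(K\) is the degree of the least effective divisor bounding all their poles. The height of a matrix or polynomial is that of its coefficients.

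A polynomial of degree \(e\) over \(\IK\) in a family of height \(h\) has height at most \(eh\). Moreover, \(h(m^{[Q]})=Qh(m)\) and \(h(1/\varphi)=h(\varphi)\). In particular, a nonzero function \(\varphi\) vanishes along at most \(h(\varphi)\) prime divisors.

\begin{lemma}\label{lem:height}
The Hasse derivatives of order at most \(i\) of a family of height \(h\) form a family of height at most \((i+1)h+2id^2\).
\end{lemma}

\begin{proof}
For a prime divisor \(Z\), put \(b=1\) if \(Z\) lies at infinity and \(b=f_z\) otherwise. We claim that
\begin{equation}\label{eq:local}
\tau(\cO_Z)\subset\cO_Z[[s/b^2,t/b^2]].
\end{equation}

Let \(R\) be the affine coordinate ring of \(X\) and \(\tilde R\) its normalization. Put \(s=f_z^2s'\), \(t=f_z^2t'\) and \(\tau z=z+f_z\zeta\). After division by \(f_z^2\), the equation \(f(\tau u,\tau v,\tau z)=0\) reads
\[
\zeta+f_us'+f_vt'+(\text{terms of higher order in \(s',t',\zeta\) over \(R\)})=0.
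\]
Hence \(\zeta\in R[[s',t']]\), and \(\tau P\in P+f_z\cdot(s',t')R[[s',t']]\) for every \(P\in R\). By Euler's lemma on the different, every element of \(\tilde R\) has the form \(P/f_z\) with \(P\in R\). Applying the last inclusion to \(P\) and to \(f_z\), we get \(\tau(\tilde R)\subset\tilde R[[s',t']]\). Localizing proves \eqref{eq:local} in the affine part.

If \(Z\) lies at infinity, the polynomial \(f(u+s,v+t,z+\zeta)/u^{d-1}\) has coefficients in \(\cO_Z\), and the coefficient of \(\zeta\) is a unit. Thus \(\tau z-z\in\cO_Z[[s,t]]\). Since \(\cO_Z\) is a localization of \(\IK[1/u,v/u,z/u]\), we obtain \eqref{eq:local} again.

If \(\varphi\notin\cO_Z\), then \(\varphi^{-1}\in\cO_Z\). Inverting \(\tau(\varphi^{-1})\) shows that the derivatives of \(\varphi\) of order at most \(i\) lie in \(\varphi^{i+1}b^{-2i}\cO_Z\). The lemma follows, because the zero divisor of \(f_z\) has degree \(d(d-1)\).
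\end{proof}

\subsection{Slope equations}

From now on we disregard the at most \(d^2\) lines on which \(f_z\) vanishes. The surface is smooth at the generic point of any other line \(\ell\). If \(\varphi\) is regular along \(\ell\), then so are its derivatives by \eqref{eq:local}, and \(\tau\varphi(T,c_\ell T)\) restricts to the Taylor expansion of \(\varphi|_\ell\) in the parameter \(u\).

\begin{definition}
A polynomial \(E\in K[w]\) is a \emph{slope equation} if, for almost all lines \(\ell\), its coefficients are regular along \(\ell\) and \(E(c_\ell)\) vanishes on \(\ell\).
\end{definition}

\begin{lemma}\label{lem:res}
Let \(\delta,\delta'\geq1\). If \(E,E'\) are coprime slope equations of degrees at most \(\delta,\delta'\), then
\[
|{\Fn X}|\leq\delta'h(E)+\delta h(E')+O(q_*d^2).
\]
\end{lemma}

\begin{proof}
This is clear if one of the two polynomials is a nonzero element of \(K\). Otherwise, their resultant is a nonzero function of height at most \(\delta'h(E)+\delta h(E')\) that vanishes on almost all lines.
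\end{proof}

\begin{lemma}\label{lem:noroot}
The polynomials \(D_iz\), \(i\geq2\), are slope equations, and \(D_2z,\dots,D_dz\) have no common root in \(\bar K\).
\end{lemma}

\begin{proof}
The first claim holds because \(z\) is linear along each line. A common root would give a line over \(\bar K\) meeting \(X\) at its generic point with multiplicity greater than \(d\), hence contained in \(X_{\bar K}\). This is impossible, since the finitely many lines of \(X_{\bar K}\) are defined over \(\IK\).
\end{proof}

\subsection{Hermitian and ruled surfaces}

The following two lemmas are classical in substance. For the second, compare \cite[\S7]{Ko}.

\begin{lemma}\label{lem:qbic}
Let \(q>1\) be a power of \(p\), and let \(A\) be a \(4\times4\) matrix over \(\IK\) of rank at least \(3\). If the form \((\xi^{[q]})^TA\xi\) vanishes on \(X\), then \(X\) is Hermitian or \(|{\Fn X}|\leq2d^2\).
\end{lemma}

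\begin{proof}
If \(A\) is invertible, the form becomes \(\sum\xi_i^{q+1}\) after a linear change of coordinates (see \cite{Be} or \cite[\S1]{PRS}).

Suppose that \(A\) has rank \(3\), and let \(W\subset\IK^4\) be the \(2\)-dimensional subspace corresponding to a line of \(X\). Then \(AW\subset(W^{[q]})^\perp\). Either \(W\) contains the kernel of \(A\), or equality holds and \(W^{[q]}\) contains the kernel of \(A^T\). Thus every line passes through one of two fixed points. The lines of \(X\) through a point form a finite subset of \(\IP^2\) defined by forms of degree at most \(d\), so there are at most \(d^2\) of them.
\end{proof}

\begin{lemma}\label{lem:ruled}
Let \(S\subset\IP^3\) be an irreducible surface of degree \(e\geq3\) which is Hermitian or contains infinitely many lines. With at most \(e^2\) exceptions, a line of \(S\) meets the other lines of \(S\) in at most \(e^2\) points.
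\end{lemma}

\begin{proof}
A line \(W\) on the Fermat surface of degree \(q+1\) satisfies \(W^{[q]}=W^\perp\), so it is defined over \(\mathbb F_{q^2}\). It therefore meets the other lines in at most \(q^2+1\) points.

Now let \(\Gamma\) be a complete irreducible curve of lines on \(S\). Its members cover \(S\). If they are concurrent, then \(S\) is a cone, all its lines pass through the vertex, and we are done. Suppose that they are not.

Call a line a \emph{directrix} if it meets infinitely many members of \(\Gamma\), hence all of them. Every line of \(S\) outside \(\Gamma\) is a directrix. Two directrices are skew, since otherwise the members of \(\Gamma\) would be concurrent or coplanar. Three directrices would force \(S\) to be a quadric, so there are at most two.

The map from the universal line over \(\Gamma\) to \(S\) is finite. It is generically injective, because a general member of \(\Gamma\) is not a directrix. Hence it is injective over the normal locus of \(S\), and two members of \(\Gamma\) can meet only at singular points. At most \(e(e-1)\) lines lie in the singular locus, and any other line contains at most \(e-1\) singular points. If such a line is not a directrix, it meets the other lines in at most \(e+1\) points.
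\end{proof}

\section{Bounds on the number of lines}\label{sec:core}

\subsection{Equations of low degree}

The argument with binomial coefficients in the next proof is of the kind used in \cite{SV} and \cite{Vo}.

\begin{proposition}\label{prop:low}
If there is a nonzero slope equation \(E\) of degree at most \(2\) and height \(O(d^2)\), then \(X\) has few lines.
\end{proposition}

\begin{proof}
Write \(E=\sum e_iw^i\), and let \(E_j(w)\) be the coefficient of \(T^j\) in \(\sum\tau e_i(T,wT)w^i\). Since slopes are constant, the \(E_j\) are slope equations with the same exceptional lines as \(E\). Consider the polynomials
\begin{equation}\label{eq:list}
E_j\quad(1\leq j\leq2q_*),\qquad D_jz\quad(2\leq j\leq2q_*).
\end{equation}
It suffices to show that no root \(w_0\) of \(E\) is a root of all of them. Indeed, a general \(\IK\)-linear combination of them is then coprime to \(E\). It has degree \(O(q_*)\) and height \(O(q_*d^2)\) by Lemma~\ref{lem:height}, so Lemma~\ref{lem:res} applies.

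If \(p=2\), then \(q_*\geq d\) and we conclude by Lemma~\ref{lem:noroot}. If \(p\neq2\), we may assume that \(E\) is monic with simple roots, replacing \((w-w_0)^2\) by \(w-w_0\) if necessary. The map \(\tau\) extends to the separable extension \(K(w_0)\). Let \(r\leq\infty\) be the order in \(T\) of \(\tau w_0(T,w_0T)-w_0\). If \(r\) is finite, then \(E_r(w_0)\neq0\).

Suppose that \(\varphi\in K(w_0)\) satisfies \(D_j\varphi(w_0)=0\). Apply \(\tau\) to this identity, substitute \((s,t)=(T,w_0T)\), and reduce modulo \(T^r\). By iterativity, we get
\begin{equation}\label{eq:binom}
\binom{j+l}{l}D_{j+l}\varphi(w_0)=0\qquad\text{for }0\leq l<r.
\end{equation}

If \(r\leq d\), we take \(\varphi=w_0\) in \eqref{eq:binom} and find that \(\binom rl=0\) in \(\IK\) for \(0<l<r\). Hence \(r\) is \(1\) or a power of \(p\). So \(r\leq q_*\), and \(E_r\) occurs in \eqref{eq:list}.

If \(r>d\), let \(i\geq2\) be minimal with \(D_iz(w_0)\neq0\). By Lemma~\ref{lem:noroot}, \(i\leq d\). Taking \(\varphi=z\), we find that \(\binom il=0\) for \(1\leq l\leq i-2\). Hence \(i\) is \(2\) or a power of \(p\), and \(D_iz\) occurs in \eqref{eq:list}.
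\end{proof}

\subsection{Flexy surfaces}\label{sub:flexy}

If \(D_2z\neq0\), then \(X\) has few lines by Proposition~\ref{prop:low}. For the rest of this section we assume that \(D_2z=0\). We first write \(z\) in the form familiar from the theory of non-reflexive curves \cite{GV,Pa}.

The functions \(z-uz_u-vz_v\), \(z_u\) and \(z_v\) have vanishing differentials. They are not all constant, since \(X\) is not a plane. Hence \(p>0\), and there is a largest power \(q>1\) of \(p\) such that all three lie in \(K^{[q]}\). Their \(q\)-th roots form a row vector \(\rho=(\rho_0,\rho_1,\rho_2)\) of height \(O(d^2)\), and
\begin{equation}\label{eq:z}
z=\rho^{[q]}x.
\end{equation}
The linear forms \(\lambda_1=\rho_u^{[q]}\) and \(\lambda_2=\rho_v^{[q]}\) are not both zero, and they have height \(O(qd^2)\). Expanding \eqref{eq:z} gives \(D_iz=0\) for \(2\leq i<q\), and
\begin{equation}\label{eq:Dq}
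D_qz=(\lambda_1+w^q\lambda_2)x,\qquad D_{q+1}z=(\lambda_1+w^q\lambda_2)(0,1,w)^T.
\end{equation}
In particular, \(q\leq d\) by Lemma~\ref{lem:noroot}, so \(q\leq q_*\).

\begin{lemma}\label{lem:dep}
If \(\rho_u\) and \(\rho_v\) are linearly dependent, then \(X\) has few lines.
\end{lemma}

\begin{proof}
Write \(\rho_u=\alpha r\) and \(\rho_v=\beta r\), where \(r\) is a nonzero one of the two vectors. Then \(D_qz=(\alpha+\beta w)^q\,r^{[q]}x\). The last factor is nonzero by (F2) and has height \(O(qd^2)\). Hence \(\alpha+\beta w\) is a slope equation, and Proposition~\ref{prop:low} applies.
\end{proof}

Assume from now on that \(\rho_u\) and \(\rho_v\) are independent, and put
\[
\psi=-\lambda_1(x)/\lambda_2(x).
\]
Then \(h(\psi)=O(qd^2)\), and \(w^q-\psi\) is a slope equation. The nonzero linear form \(\lambda_1+\psi\lambda_2\) vanishes at \(x\), so (F2) shows that \(\psi\notin K^{[p]}\). Thus \(w^q-\psi\) is irreducible. By Lemma~\ref{lem:res}, every nonzero slope equation \(E\) of degree at most \(\delta\), where \(1\leq\delta<q\), yields
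\begin{equation}\label{eq:cost}
|{\Fn X}|=O\bigl(q\,h(E)+\delta qd^2+q_*d^2\bigr).
\end{equation}

\begin{lemma}\label{lem:smallq}
If \(q^2\leq20d\), then \(X\) has few lines.
\end{lemma}

\begin{proof}
By \eqref{eq:Dq}, \(E=(\lambda_1+\psi\lambda_2)(0,1,w)^T\) is a slope equation of height \(O(qd^2)\). It is nonzero, because \(x\), \((0,1,0)^T\) and \((0,0,1)^T\) form a basis. Now use \eqref{eq:cost} and \(q^2\leq q_*\).
\end{proof}

We therefore also assume that \(q^2>20d\). Put \(k=\lfloor(d-1)/q\rfloor\). Since \(q\leq d\), we have \(q>20\), and consequently
\begin{equation}\label{eq:size}
k+5<q,\qquad 2d/q+2<q.
\end{equation}

\subsection{Linearizing the Gauss map}

Let \(g=(1,\rho_0,\rho_1,\rho_2)^T\). The vectors \(g,g_u,g_v\) are independent. Up to order and signs, \(g^{[q]}\) consists of the coefficients of the tangent plane.

Along a line \(\ell\subset X\), the tangent plane moves in a pencil and is given by polynomials of degree at most \(d-1\). Taking \(q\)-th roots, we obtain the following property.
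\begin{itemize}
\item[(G)] The vector \(g|_\ell\) is proportional to a vector of polynomials in \(u\) of degree at most \(k\), with values in a \(2\)-dimensional subspace of \(\IK^4\).
\end{itemize}
In particular, the coordinates of
\[
W_i=g\wedge D_1g\wedge D_ig\qquad(i\geq2)
\]
are slope equations of degree at most \(i+1\) and height \(O(id^2)\).

The next lemma is a finite-order version of the classical theorem that a local map taking lines to lines is projective.

\begin{lemma}\label{lem:proj}
Let \(n\geq2\), and suppose that \(W_2=\dots=W_n=0\). Let \(Q\) be the least power of \(p\) with \(Q\geq n-1\). Then \(g\) is a multiple of \(m^{[Q]}x\), where \(m\) is a \(4\times3\) matrix over \(K\) of height \(O(d^2)\) with one entry equal to \(1\).
\end{lemma}

\begin{proof}
We first show that \(G=\tau g\) is a projective map up to order \(n\). Put \(\sigma=(s,t)\) and \(y=(y_1,y_2)\), and write \(G(\sigma+Ty)=\sum G_i(\sigma,y)T^i\). Applying \(\tau\) to the coefficients of \(W_i\) and homogenizing, we get
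\begin{equation}\label{eq:coll}
G_0\wedge G_1\wedge G_i=0\qquad(2\leq i\leq n).
\end{equation}
These conditions are preserved when \(G\) is multiplied by a unit of \(K[[s,t]]\) or by a matrix in \(\mathrm{GL}_4(K)\). By such operations we can arrange that the first coordinate of \(G\) is \(1\), and that the other three are \((s,t,0)\) plus terms of degree at least \(2\).

Let \(P\) be the lowest nonzero homogeneous part of these extra terms, and suppose that its degree \(j\) is at most \(n\). The part of \eqref{eq:coll} of lowest degree in \(\sigma\) says that the coefficients of \(T^2,\dots,T^j\) in
\[
(y_1,y_2,0)\wedge P(\sigma+Ty)
\]
vanish. The coefficient of \(T^j\) gives \(P=a\cdot(s,t,0)\) for a form \(a\) of degree \(j-1\). If \(j=2\), we remove \(P\) by adding to the first coordinate of \(G\) the linear form \(a\) in the next two, and dividing by the result. So we may assume that \(j\geq3\). The coefficient of \(T^{j-1}\) then gives \(a(y)(y_1t-y_2s)=0\), a contradiction.

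Undoing the normalizations, we find a \(4\times3\) matrix \(M\) over \(K\) and a polynomial \(\Lambda=1+\alpha s+\beta t\) such that
\begin{equation}\label{eq:osc}
\tau g\equiv\Lambda^{-1}M\,\tau x\pmod{(s,t)^{n+1}}.
\end{equation}

We now show that the ratios of the entries of \(M\) are \(Q\)-th powers. Let \(C_0,C_1,C_2\) be the columns of \(M\). Comparing terms of degree at most \(2\) in \eqref{eq:osc} gives
\begin{gather*}
\partial_u^{(2)}g+\alpha g_u=0,\qquad\partial_v^{(2)}g+\beta g_v=0,\\
C_1=g_u+\alpha g,\qquad C_2=g_v+\beta g,\qquad C_0=g-uC_1-vC_2,
\end{gather*}
where \(\partial^{(2)}\) denotes the second Hasse derivative. Choose a nonzero coordinate of \(g_u\) and one of \(g_v\). These formulas then express \(M\) rationally in \(u\), \(v\) and the derivatives of \(g\) of order at most \(2\). Hence \(h(M)=O(d^2)\).

The same expression, applied to \(\tau u,\tau v,\tau g\) with derivatives taken in \(s,t\), gives \(\tau M\). Applied with the right-hand side of \eqref{eq:osc} in place of \(\tau g\), it gives \(\alpha/\Lambda\) and \(\beta/\Lambda\) in place of \(\alpha\) and \(\beta\), and therefore the matrix \(M/\Lambda\). Thus \(\tau M\equiv M/\Lambda\) modulo \((s,t)^{n-1}\). By (F1), after dividing \(M\) by one of its nonzero entries, all entries lie in \(K^{[Q]}\).
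\end{proof}

\begin{definition}
Let \(Q>1\) be a power of \(p\). A \emph{linearization of level \(Q\)} is a \(4\times4\) matrix \(m\) over \(K\), with one entry equal to \(1\), such that \(g\) is a multiple of \(m^{[Q]}\hat x\). If \(Q\leq q\), we also require the last column of \(m\) to be zero.
\end{definition}

Since the entries of \(m^{[Q]}\) have vanishing differentials, its image contains \(g,g_u,g_v\). So a linearization has rank at least \(3\).

\begin{proposition}\label{prop:start}
Either \(X\) has few lines, or there is a linearization of height \(O(d^2)\) whose level \(Q\) satisfies \(k+3\leq Q\leq q\).
\end{proposition}

\begin{proof}
If \(W_2=\dots=W_{k+4}=0\), apply Lemma~\ref{lem:proj} and \eqref{eq:size}.

Otherwise, let \(i\leq k+4\) be minimal with \(W_i\neq0\). By \eqref{eq:cost} and \eqref{eq:size}, we have \(|{\Fn X}|=O(qid^2+q_*d^2)\). This settles the case \(i=2\). If \(i\geq3\), Lemma~\ref{lem:proj} makes \(g\) a multiple of \(m^{[Q]}x\) for a power \(Q\geq i-2\). Such a relation implies \(W_j=0\) for \(j<Q\), so \(Q\leq i\). Hence \(qQ\leq q(k+4)\leq5d\). As \(qQ\) is a power of \(p\), we get \(qi\leq3qQ\leq3q_*\), and \(X\) has few lines.
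\end{proof}

\subsection{Raising the level}

We will use the following elementary remark: if \(M\) is an injective linear map and \(M\xi\wedge M'\xi=0\) for all \(\xi\), then \(M'\) is a scalar multiple of \(M\).

\begin{proposition}\label{prop:raise}
Let \(m\) be a linearization of height \(O(d^2)\) and level \(Q\), where \(k+3\leq Q\leq2d\). Either \(X\) has few lines, or there is a linearization \(m'\) of level \(pQ\). In the latter case one can take \(h(m')\leq h(m)\) if \(Q\neq q\), and \(h(m')=O(d^2)\) if \(Q=q\).
\end{proposition}

\begin{proof}
Let \(\ell\) be a line of slope \(c\) along which \(m\) is regular, and let \(\gamma(u)\) be the polynomial vector given by (G). Expanding the identity \(\gamma\wedge m^{[Q]}\hat x=0\) along \(\ell\), we get
\[
\gamma(u+T)\wedge m^{[Q]}\hat x(u+T)+T^Q\,\gamma\wedge(m_u+cm_v)^{[Q]}\hat x\equiv0\pmod{T^{Q+1}}.
\]
The first summand has degree at most \(k+1<Q\) in \(T\), so the second vanishes. Thus \(a+c^Qb\) vanishes on \(\ell\), where
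\[
a=g\wedge m_u^{[Q]}\hat x,\qquad b=g\wedge m_v^{[Q]}\hat x
\]
have height \(O(Qd^2)\). Moreover, \(c^q=\psi\) on almost all lines. Hence almost all lines lie in the zero locus of
\begin{equation}\label{eq:elim}
a^{[q/Q]}+\psi\,b^{[q/Q]}\quad\text{if }Q<q,\qquad\qquad a+\psi^{Q/q}\,b\quad\text{if }Q\geq q.
\end{equation}
This vector has height \(O(\max(q,Q)d^2)=O(q_*d^2)\). So either \(X\) has few lines, or \eqref{eq:elim} is zero. Assume the latter.

Define \(\iota\colon K^3\to K^4\) by \(\iota\xi=(\xi,\rho^{[q]}\xi)\), so that \(\iota x=\hat x\). Put
\[
M=m^{[Q]}\iota,\qquad M_1=m_u^{[Q]}\iota,\qquad M_2=m_v^{[Q]}\iota.
\]
These matrices have entries in \(K^{[\min(q,Q)]}\). The map \(M\) is injective, since its image contains \(g,g_u,g_v\).

\smallskip
\emph{Case \(Q<q\).} Since \(\psi\notin K^{[p]}\), the vanishing of \eqref{eq:elim} gives \(a=b=0\). As \(Q\geq3\), it follows from (F2) that \(M\xi\wedge M_i\xi=0\) identically. Hence \(m_u\) and \(m_v\) are multiples of \(m\). One entry of \(m\) equals \(1\), so \(m_u=m_v=0\), and we take the entrywise \(p\)-th root of \(m\).

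\smallskip
In the remaining cases, put \(e=Q/q\). By \eqref{eq:size} we have \(e+2<q\). Clearing denominators in \eqref{eq:elim} and applying (F2), we obtain the polynomial identity
\begin{equation}\label{eq:formal}
\lambda_2(\xi)^e\,M\xi\wedge M_1\xi=\lambda_1(\xi)^e\,M\xi\wedge M_2\xi.
\end{equation}
Since \(\lambda_1\) and \(\lambda_2\) are independent, \(\lambda_i^e\) divides \(M\xi\wedge M_i\xi\).

\smallskip
\emph{Case \(Q=q\).} Regard \(m\) as a \(4\times3\) matrix of rank \(3\). Taking \(q\)-th roots of the coefficients in \eqref{eq:formal}, we see that \((\partial\rho)\xi\) divides \(m\xi\wedge(\partial m)\xi\) for each of the derivations \(\partial=\partial_u,\ \partial_v,\ \partial_u+\partial_v\). So \(\partial m\) is a multiple of \(m\) on the kernel of \(\partial\rho\). Hence there are scalars \(\theta_i\) and column vectors \(y_i\) with
\begin{gather*}
m_u=\theta_1m+y_1\rho_u,\qquad m_v=\theta_2m+y_2\rho_v,\\
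m_u+m_v=\theta_3m+y_3(\rho_u+\rho_v).
\end{gather*}
By comparing ranks, we have
\begin{equation}\label{eq:rank}
\theta m=y'\rho_u+y''\rho_v\quad\Longrightarrow\quad\theta=0,\ \ y'=y''=0.
\end{equation}
Thus \(y_1=y_2=y_3\); call this vector \(y\). By \eqref{eq:rank}, the pair \((\theta_1,y)\) is the unique solution of a linear system of bounded size and height \(O(d^2)\). So \(h(y)=O(d^2)\).

The equality \(m_{uv}=m_{vu}\) now reads
\[
(\partial_v\theta_1-\partial_u\theta_2)\,m=(y_u-\theta_1y)\rho_v-(y_v-\theta_2y)\rho_u.
\]
Using \eqref{eq:rank} again, we find \(y_u=\theta_1y\) and \(y_v=\theta_2y\). Therefore the \(4\times4\) matrix
\[
\tilde m=(\,m-y\rho\mid y\,)
\]
satisfies \(\tilde m_u=\theta_1\tilde m\) and \(\tilde m_v=\theta_2\tilde m\), so the ratios of its entries are \(p\)-th powers. Moreover, \(\tilde m^{[q]}\hat x=m^{[q]}x\) by \eqref{eq:z}. We obtain \(m'\) by dividing \(\tilde m\) by a nonzero entry and taking \(p\)-th roots.

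\smallskip
\emph{Case \(Q>q\).} Here \(e\geq2\), so \(M\xi\wedge M_1\xi=\lambda_1(\xi)^2\omega\) for some \(\omega\in\bigwedge^2K^4\). Then \(\omega\wedge M\xi=0\) for all \(\xi\), which forces \(\omega=0\) because \(M\) has rank \(3\). Hence \(M_1=\theta M\) for some \(\theta\in K\). In other words, \(m_u^{[Q]}-\theta m^{[Q]}\) vanishes on the image of \(\iota\), and so has rank at most \(1\).

We claim that \(\theta\in K^{[Q]}\). Let \(U\) be an invertible \(3\times3\) submatrix of \(m^{[Q]}\), and let \(V\) be the corresponding submatrix of \(m_u^{[Q]}\). Then \(\theta\) is an eigenvalue of \(U^{-1}V\) of geometric multiplicity at least \(2\). So it is a root of two invariant factors of this \(3\times3\) matrix over \(K^{[Q]}\). One of them is linear, which proves the claim.

The coordinates of \(\hat x\) are independent over \(K^{[Q]}\), by \eqref{eq:z}, (F2) and the maximality of \(q\). Since \((m_u^{[Q]}-\theta m^{[Q]})\hat x=0\), we get \(m_u^{[Q]}=\theta m^{[Q]}\). Looking at the entry of \(m\) equal to \(1\), we conclude that \(m_u=0\). Likewise \(m_v=0\), and we take the entrywise \(p\)-th root of \(m\).
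\end{proof}

\begin{proposition}\label{prop:end}
If there is a linearization \(m\) of level \(Q>2d\), then \(X\) is Hermitian or \(|{\Fn X}|\leq2d^2\).
\end{proposition}

\begin{proof}
Equation \eqref{eq:z} says that \((g^{[q]})^TJ\hat x=0\), where \(J\) is the signed permutation matrix with \(J\hat x=(-z,1,u,v)^T\). The matrix \(A=(m^{[qQ]})^TJ\) has rank at least \(3\), and the form \(\Theta(\xi)=(\xi^{[q]})^TA\xi\) vanishes at \(\hat x\). The entries of \(A\) are \(qQ\)-th powers, so applying \(\tau\) gives
\[
\Theta(\tau\hat x)\equiv0\pmod{(s,t)^{qQ}}.
\]
Now \(\tau\hat x\) is a formal parametrization of \(X_{\bar K}\) at the smooth point \(\hat x\). If \(\Theta\) did not vanish on \(X_{\bar K}\), it would cut out a curve of degree \(d(q+1)\) with a point of multiplicity at least \(qQ>d(q+1)\). This contradicts B\'ezout's theorem.

Hence \(\Theta\) is divisible by the equation of \(X\). This is a linear condition on \(A\) with coefficients in \(\IK\). We specialize \(A\) at a general point of \(X\) and apply Lemma~\ref{lem:qbic}.
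\end{proof}

\section{Proofs of the principal results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main} and Addendum~\ref{add:main}}\label{sub:main}

Since \(q_*\leq20d\), it suffices to prove the addendum.

Suppose first that \(X\subset\IP^3\). By Proposition~\ref{prop:low} and Lemmas~\ref{lem:dep} and~\ref{lem:smallq}, we may make all the assumptions of \S\ref{sub:flexy}. Unless \(X\) has few lines, Proposition~\ref{prop:start} gives a linearization, to which we apply Proposition~\ref{prop:raise} repeatedly.

The implied constants do not depend on the number of steps. Indeed, the height can increase only once, at level \(q\), and passing to the next level discards no lines. Either some step shows that \(X\) has few lines, or we reach a level greater than \(2d\) and conclude by Proposition~\ref{prop:end}.

If \(X\subset\IP^N\), a general projection to \(\IP^3\) is finite and birational onto a surface \(X'\) of degree \(d\), and it maps distinct lines to distinct lines. All but finitely many lines of \(X'\) lift to lines of \(X\), so \(X'\) is non-ruled. If \(X'\) is Hermitian, then the projection is an isomorphism and \(h^0(X,\cO(1))=4\), so \(X\) is Hermitian too. Otherwise, we apply the previous case to \(X'\). \qed

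\subsection{Proof of Theorem~\ref{thm:inc}}\label{sub:inc}

We use the degree reduction of Guth and Katz \cite{GK1,GK2}, with Theorem~\ref{thm:main} in place of the flecnodal bound. Fix \(\delta>0\) with \(\delta^{-3}>C+2\), and let \(C''\) be large in terms of \(\delta\). Put \(\nu=C''(n^{2/3}+B)\).

We argue by induction on \(n\). If some line contains at most \(\nu\) intersection points, we remove it and use \((n-1)^{5/3}+n^{2/3}\leq n^{5/3}\). Suppose then that every line contains more than \(\nu\) intersection points. We will reach a contradiction. Note that \(n>\nu\), so \(n^{1/3}>C''\).

Put \(D=\lfloor\delta n^{1/3}\rfloor\), and select each line independently with probability \(D^2/(12n)\). With probability at least \(1/2\), at most \(D^2/6\) lines are selected. In that case they lie on a surface of degree \(D\), because \((D+1)D^2/6<\binom{D+3}{3}\).

For each line \(\ell\), choose \(\lceil\nu\rceil\) other lines meeting \(\ell\) at distinct points. The expected number of selected lines among them is at least \(\nu D^2/(12n)\geq2D\). By Chernoff's inequality, the probability that at most \(D\) are selected is at most \(\exp(-D/4)<1/(2n)\). Hence some selection lies on a surface of degree \(D\) that meets every line in more than \(D\) points. This surface contains all \(n\) lines.

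One of its irreducible components \(S\), say of degree \(e\), contains at least
\[
ne/D>(C+2)eD^2\geq Ce^3+eD+e^2
\]
of the lines. At most \(eD\) of these lie on another component. Each of the remaining ones meets the other components in at most \(D\) points. It therefore meets the given lines lying on \(S\) in more than \(\nu-D\geq e^2+B\) points.

It follows that \(S\) contains more than \(B\) of the lines, so \(e\geq3\). By Lemma~\ref{lem:ruled}, the surface \(S\) is non-ruled and not Hermitian. But it contains more than \(Ce^3\) lines, contradicting Theorem~\ref{thm:main}. \qed

\section{Examples}\label{sec:ex}

Our examples are modeled on the quartics with a cuspidal line studied in \cite{Ve}. Let \(q>1\) be a power of \(p\), and let \(\varphi\in\IK[u]\) have degree \(d-1\geq q\). Consider the surface \(X_\varphi\) of degree \(d\) defined by
\[
z^q+z+uv^q+\varphi(u)v=0.
\]
Its section by the affine plane \(u=a\) is
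\[
(z+a^{1/q}v)^q+(z+\varphi(a)v)=0.
\]
If \(\varphi(a)^q\neq a\), this curve is irreducible. Since the equation of \(X_\varphi\) is monic in \(z\), the surface is irreducible too. For each of the \((d-1)q\) distinct solutions of \(\varphi(a)^q=a\), the section consists of \(q\) parallel lines.

\begin{example}\label{ex:cubic}
Let \(d\geq q+2\) and \(\varphi=u^{d-1}\). A line that lies neither at infinity nor in a plane \(u=a\) has the form \(v=\alpha u+\beta\), \(z=\gamma u+\varepsilon\). Substituting and comparing the coefficients of \(u^d\), \(u^{d-1}\), \(u\) and \(1\), we find \(\alpha=\beta=\gamma=0\) and \(\varepsilon^q+\varepsilon=0\). Hence \(X_\varphi\) is non-ruled. It is singular along the base line of the pencil \(u=a\), so it is not Hermitian. We have
\[
|{\Fn X_\varphi}|\geq(d-1)q^2.
\]
For \(d=q+2\) this gives \((d-1)(d-2)^2\) lines. For any \(d\geq p+2\), taking the largest power \(q\leq d-2\) gives at least \((d-1)^3/p^2\) lines.
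\end{example}

\begin{example}\label{ex:inc}
For \(\varphi=u^q+u\) we get the surface
\[
z^q+z+uv^q+u^qv+uv=0,
\]
which is symmetric in \(u\) and \(v\). Let \(\Sigma\) be the set of the \(q^2\) solutions of \(\varphi(a)^q=a\). The affine planes \(u=a\) and \(v=b\), with \(a,b\in\Sigma\), cut out \(n=2q^3\) lines. By B\'ezout's theorem, a plane or quadric contains at most \(2(q+1)\) of them.

Each of the \(q\) points of the surface over a pair \((a,b)\in\Sigma\times\Sigma\) lies on two of these lines. Hence there are \(q^5=(n/2)^{5/3}\) such intersection points.
\end{example}

\end{document}
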